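\documentclass[leqno,11pt,a4paper]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BF}{\mathbb{F}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\MA}{\mathcal{A}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\MF}{\mathcal{F}}
\newcommand{\MK}{\mathcal{K}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\MT}{\mathcal{T}}
\newcommand{\MW}{\mathcal{W}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}
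\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The four-sphere has no $C^0$ symplectic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $S^4$ carries no $C^0$ symplectic structure, which answers a question of Hofer. More generally, $S^{2n}$ carries no such structure unless $n$ is a power of $3$. The obstruction comes from orbifold cohomology rings of symmetric products, which we construct in the $C^0$ setting by quantizing the transition maps of an atlas.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}

A homeomorphism between open subsets of $\BR^{2n}$ is called {\it symplectic} if near every point it is a uniform limit of smooth symplectic embeddings. By the Eliashberg-Gromov theorem, a diffeomorphism with this property preserves the symplectic form. A {\it $C^0$ symplectic structure} on a topological manifold is a maximal atlas whose transition maps are symplectic homeomorphisms. We refer to \cite{BO16} for background. A basic question of the subject, usually attributed to Hofer, is whether $S^4$, or any sphere $S^{2n}$ with $n\geq 2$, has such a structure.

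There are two classical reasons why these spheres have no smooth symplectic form. The first is that $[\omega]^n$ computes the volume. The second, for $n\neq 3$, is the theorem of Borel-Serre \cite{BS53} that they have no almost complex structure. Both arguments differentiate the transition maps.

The first argument is closely related to the Calabi invariant, which is not $C^0$ continuous. On surfaces, the Calabi invariant was extended to Hameomorphisms in \cite{CHMSS22}, and again by Edtmair \cite{Edt22}. These papers use spectral invariants defined through $d$-fold symmetric products and through holomorphic curves of degree $d$, respectively, and let $d$ tend to infinity. We also work with symmetric products. However, we only need the degrees $3$ and $9$, and only the part of the theory which has energy zero. Constant curves of genus one see the Chern classes, and this turns out to be enough to carry a version of the second argument over to the $C^0$ setting.

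\begin{theorem}
\label{thm:spheres}
If $S^{2n}$ admits a $C^0$ symplectic structure, then $n$ is a power of $3$. In particular, $S^4$ does not admit one, and neither does $S^{4j}$ for any $j\geq 1$.
\end{theorem}

\begin{remark}
We do not settle the cases $n=3,9,27,\dots$. Our obstruction is modelled on Chern classes modulo $3$, so it should not be expected to exclude the almost complex manifold $S^6$.
\end{remark}

As far as we know, no sphere had been excluded before. The closest earlier work that we are aware of is by Cristofaro-Gardiner-Zhang \cite{CZ26}, who associate a bi-Lipschitz structure to a $C^0$ symplectic structure. This excludes certain non-smoothable $4$-manifolds, but it places no restriction on a smooth manifold.

\subsection{Quantization of $C^0$ symplectic manifolds}

All sheaves and cohomology groups have coefficients in $k\coloneqq\BF_3$ unless others are displayed. Tamarkin \cite{Tam18} attaches to every open set $U\subset\BR^{2n}$ a category $\MT(U)$ of sheaves, which serves as a local substitute for the Fukaya category. Our first task is to glue these categories along symplectic homeomorphisms.

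\begin{definition}
A $C^0$ symplectic manifold $M$ is {\it admissible} if it is connected and $H_i(M;\BZ)=0$ for $i=1,2,3$.
\end{definition}

In section \ref{sec:construction} we define a poset $\MB$ of round balls in the charts of $M$. We also define the {\it quantization} of a transition map, as a limit of the functors induced by its smooth approximations.

\begin{theorem}
\label{thm:quantization}
Let $M$ be admissible. There is a homotopy coherent diagram of categories, indexed by $\MB$, which sends each ball $B$ to $\MT(B)$ and each relation $B<B'$ to a quantization of the transition map.
\end{theorem}

Global Hamiltonian homeomorphisms were quantized by Asano-Ike \cite{AI24}; see also \cite{GV24} and \cite{AIKL25}. We follow their method of taking limits in the interleaving distance. Our maps are only locally defined, and to deal with this we adapt the trick of exchanging two factors used by Buhovsky-Humili\`ere-Seyfaddini \cite{BHS21}.

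\subsection{Orbifold cohomology}

Let $M$ have dimension $2n$. The symmetric group $S_m$ acts on $M^m$ and on $E\coloneqq(\BR^n)^m$. For $g\in S_m$, let $\Fix(g)\subset M^m$ and $E^g\subset E$ be the fixed sets, and let $|g|$ be $m$ minus the number of cycles of $g$. We identify $M$ with the small diagonal in $M^m$. If $G$ is a $3$-group, possibly trivial, we write $H_G^*$ for Borel equivariant cohomology. A real representation $V$ of $G$ has an Euler class $e(V)\in H^*(BG)$, defined up to sign.

\begin{theorem}
\label{thm:ring}
Let $M$ be admissible. For every $3$-subgroup $G\subset S_m$, with centralizer $Z(G)$, there is a graded associative $H_G^*(M^m)$-algebra
\begin{equation*}
R_G=\bigoplus_{g\in Z(G)}H_G^*(\Fix(g))\,\theta_g,\qquad \deg\theta_g=n|g|,\qquad \theta_1=1.
\end{equation*}
We have $\theta_g\theta_h=\mu_{g,h}\theta_{gh}$ for classes $\mu_{g,h}\in H_G^*(\Fix(gh))$ with the following properties.
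\begin{enumerate}
\item {\bf (Forgetting)} Up to sign, the image of $\mu_{g,h}$ in $H^*(\Fix(gh))$ is the corresponding class for the trivial group.
\item {\bf (Symmetry)} If $\gamma\in S_m$ normalizes $G$, then $\gamma$ carries $\mu_{g,h}$ to $\pm\mu_{\gamma g\gamma^{-1},\gamma h\gamma^{-1}}$.
\item {\bf (Support)} The class $\mu_{g,g^{-1}}$ restricts to zero on $M^m\setminus\Fix(g)$.
\item {\bf (Cocycle)} The restrictions to $H_G^*(M)$ satisfy $\mu_{g,h}\,\mu_{gh,l}=\mu_{h,l}\,\mu_{g,hl}$.
\item {\bf (Normalization)} The restriction of $\mu_{g,h}$ to a point of $M$ is
\begin{equation*}
\pm\, e\big(E/(E^g+E^h)\big)\; e\big(E^{gh}/(E^g\cap E^h)\big)\in H^*(BG).
\end{equation*}
\end{enumerate}
\end{theorem}

\begin{remark}
For almost complex manifolds, rings of this kind are due to Chen-Ruan \cite{CR04} and Fantechi-G\"ottsche \cite{FG03}, and their non-equivariant structure is described by the formulas of Lehn-Sorger \cite{LS03}. The equivariant structure is what matters here. In the classical theory, if $m=3$ and $G$ is generated by a $3$-cycle $g$, then $\mu_{g,g}$ counts constant tori with an automorphism of order $3$. It has the form $\pm\sum_i c_i(M)u^{n-i}$ for a generator $u$ of $H^2(BG)$. This explains our strategy, but we do not use any comparison with the classical theory.
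\end{remark}

\noindent{\bf Organization.} In \S\ref{sec:construction} we prove Theorems \ref{thm:quantization} and \ref{thm:ring}. The results from microlocal sheaf theory which we quote are collected in \S\ref{subsec:tamarkin}. The basic $C^0$ estimate is proved in \S\ref{subsec:local}, transition maps are quantized in \S\ref{subsec:transition} and glued in \S\ref{subsec:gluing}, and the ring is built in \S\ref{subsec:ring}. In \S\ref{sec:application} we deduce Theorem \ref{thm:spheres}, using only the statement of Theorem \ref{thm:ring}. The appendices contain lemmas on limits and the computation of the linear model.

\section{Construction of the orbifold cohomology ring}
\label{sec:construction}

\subsection{Tamarkin categories}
\label{subsec:tamarkin}

By a sheaf we mean an object of the unbounded derived $\infty$-category of sheaves of $k$-vector spaces, and $\Hom$ denotes the complex of morphisms. Let $V$ be a finite dimensional real vector space and write points of $T^*(V\times\BR)$ as $(y,t;\xi,\tau)$. The category $\MT(T^*V)$ is the left orthogonal of the sheaves on $V\times\BR$ with microsupport in $\{\tau\leq0\}$. The {\it reduced microsupport} $\ms(F)\subset T^*V$ is the closure of the set of all $(y,\xi/\tau)$, where $(y,t;\xi,\tau)$ lies in the microsupport of $F$ and $\tau>0$. For an open set $U\subset T^*V$, the subcategory $\MT(U)\subset\MT(T^*V)$ is the left orthogonal of the objects $F$ with $\ms(F)\cap U=\emptyset$.

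For $V=0$ we obtain a category $\MT$ which is symmetric monoidal under convolution, denoted by $\otimes$. It acts on every $\MT(U)$. Let $\Cat$ be the symmetric monoidal $\infty$-category of presentable $\MT$-module categories. Functors between such categories are always $\MT$-linear and preserve colimits.

Set $T_c\coloneqq k_{[c,\infty)}\otimes-$. For $c\geq0$ there is a natural map $\eta_c:F\to T_cF$. We often omit $T_c$ when composing morphisms. A {\it shift} of $F$ is an object $T_cF[d]$ with $(c,d)\in\BR\times\BZ$. An {\it $\epsilon$-interleaving} is a pair of maps $F\to T_\epsilon F'$ and $F'\to T_\epsilon F$ whose two composites are $\eta_{2\epsilon}$. The infimum of such $\epsilon$ is the {\it distance} between $F$ and $F'$, and limits of sequences of objects refer to this distance. Functors do not increase it.

\begin{definition}
Let $a>0$. An object $F$ is {\it $a$-rigid} if $\Hom(F,T_cF)$ vanishes for $c<0$ and has one-dimensional total cohomology, spanned by $\eta_c$, for $0\leq c<a$.
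\end{definition}

We put $X\coloneqq T^*\BR^n=\BR^{2n}$. A {\it ball} in $X$ is an open round ball centred at the origin. If its radius is $r$, its capacity is $\pi r^2$.

\begin{theorem}
\label{thm:facts}
The following statements are known.
\begin{enumerate}
\item {\bf (Kernels)} The external product $\boxtimes$ identifies $\MT(T^*V)\otimes\MT(T^*V')$ with $\MT(T^*(V\times V'))$, compatibly with permutations of factors. Convolution identifies the latter category with the category of functors $\MT(T^*V')\to\MT(T^*V)$.
\item {\bf (Projectors)} The projector $P_U$ onto $\MT(U)$ is part of an exact triangle of functors $P_U\to\id\to Q_U$. We have $\ms(P_UF)\subset\ol U$ and $P_{U\times U'}=P_U\boxtimes P_{U'}$.
\item {\bf (Hamiltonians)} A compactly supported time-dependent Hamiltonian $H$ on $T^*V$, with time-one map $\phi_H$, induces an equivalence $K_H$ with $\ms(K_HF)=\phi_H(\ms(F))$. Composites and inverses of these equivalences are of the same form. For a nondecreasing smooth family $H_r$, the kernels $K_{H_r}$ are the slices $\MK_r$ of one sheaf $\MK$, and there are continuation maps
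\begin{equation}
\label{eq:continuation}
\MK_{r_0}\xleftarrow{\ \sim\ }\pi_*\big(\MK|_{[r_0,r_1]}\big)\longrightarrow\MK_{r_1},
\end{equation}
where $\pi$ forgets $r$. They depend only on $H_{r_0}$ and $H_{r_1}$.
\item {\bf (Wrapping)} If $H_j\in C_c^\infty(U)$ is a nondecreasing sequence of non-negative functions which tends to $+\infty$ at every point of $U$, then $Q_U=\colim_jK_{H_j}$.
\item {\bf (Balls)} If $B$ is a ball of capacity $a$, then the kernel $P_B$ is $a$-rigid, and $\eta_c$ vanishes on it for $c>a$.
\item {\bf (Lipschitz estimate)} Let $\MF\in\MT(T^*(V\times\BR_s))$. If the coordinate dual to $s$ has absolute value at most $\epsilon$ on $\ms(\MF)$, then the distance between the slices $\MF_s$ and $\MF_{s'}$ is at most $\epsilon|s-s'|$.
\item {\bf (Completeness)} Every Cauchy sequence in $\MT(T^*V)$ has a limit.
\end{enumerate}
\end{theorem}

For (1), (2) and (4) see Kuo-Shende-Zhang \cite{KSZ23}, which builds on \cite{Kuo23}, and also \cite{Zha24}. Statement (3) is the theorem of Guillermou-Kashiwara-Schapira \cite{GKS12}; see also \cite{Kuo23}. Statement (5) is the computation of the filtered symplectic cohomology of a ball \cite{Chi17,KSZ23}. For (6) see \cite{Tam18,AI20}. In the form stated here, it holds because Tamarkin's Fourier transform of $\MF$ in the variable $s$ is supported over $[-\epsilon,\epsilon]$. Statement (7) is proved in \cite{AI24} and \cite{GV24}.

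We record some formal consequences. We have $\MT(U)\otimes\MT(U')=\MT(U\times U')$, and functors $\MT(U)\to\MT(U')$ are the same as kernels $A$ with $A=P_{U'}AP_U$. If $U$ and $U'$ have disjoint closures, then $\MT(U)$ and $\MT(U')$ are mutually orthogonal. Moreover $K_HP_U=P_{\phi_H(U)}K_H$. Since $P_UF=0$ precisely when $\ms(F)$ misses $U$, the product formula for projectors shows that $\ms(F\boxtimes F')\subset\ms(F)\times\ms(F')$ and that $K_H\boxtimes\id$ moves reduced microsupports by $\phi_H\times\id$.

\subsection{A local $C^0$ estimate}
\label{subsec:local}

\begin{prop}
\label{prop:local}
There is a constant $\Lambda>1$, depending only on $n$, with the following property. For every ball $B$ and every $\epsilon>0$ there is $\delta>0$ such that if $|\phi_H-\id|\leq\delta$ on $\Lambda B$, then $K_HP_B$ is within distance $8\epsilon$ of a shift of $P_B$.
\end{prop}

\begin{proof}
Let $r$ and $a$ be the radius and the capacity of $B$. We abbreviate $P=P_B$ and $K=K_H$, and we may assume that $16\epsilon<a$. Choose $f\in C_c^\infty(\BR^n)$ with $f\geq0$ and $f(0)>a$, and set
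\begin{equation*}
F\coloneqq k_{\{0\leq t<f(y)\}}\in\MT(X).
\end{equation*}
This is the fibre of the map $k_{\{t\geq0\}}\to k_{\{t\geq f(y)\}}$. So $\ms(F)$ lies over the support of $f$, in the union of the zero section and the graph of $-df$. Rescaling $f$ together with $B$, we find $\Lambda$ independent of $B$ such that all points of $\ol B\times\ms(F)$ have norm less than $\Lambda r$.

{\bf Step 1:} {\it Let $K'$ be the conjugate of $K$ by $y\mapsto-y$. If $\delta$ is small, then $KP\boxtimes F$ and $P\boxtimes K'F$ are $\epsilon$-interleaved.}

All operations in this step act on the output variable of the kernel $P$ and on the variable of $F$. The input variable of $P$ is a parameter. Consider the rotations
\begin{equation*}
\rho_s(y,y')\coloneqq(y\cos s-y'\sin s,\ y\sin s+y'\cos s).
\end{equation*}
Their cotangent lifts preserve the norm on $X\times X$ and form the flow of a quadratic Hamiltonian $q$. Regard $P\boxtimes F$ as a constant family over $\BR_s$. Apply to it the diffeomorphism $(y,y',s)\mapsto(\rho_s(y,y'),s)$, then $K\boxtimes\id$, and then the inverse diffeomorphism. The result $\MF$ has slices $\MF_0=KP\boxtimes F$ and $\MF_{\pi/2}=P\boxtimes K'F$. Following the reduced microsupport through the three operations, we see that on $\ms(\MF)$ the coordinate dual to $s$ has the form
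\begin{equation*}
\pm\big(q((\phi_H\times\id)(z))-q(z)\big)\qquad\text{with}\quad|z|<\Lambda r.
\end{equation*}
This tends to zero uniformly with $\delta$, so the Lipschitz estimate applies.

{\bf Step 2:} {\it The map $\eta_{2\epsilon}$ of $KP$ factors through a finite direct sum of objects $P\otimes I$, where each $I$ is a bar, i.e.\ has the form $k_{[b,b')}[d]$ with $b<b'\leq\infty$.}

By \cite{GKS12}, the functor $K'$ takes each of $k_{\{t\geq0\}}$ and $k_{\{t\geq f\}}$ to a simple sheaf which vanishes for $t\ll0$ and whose microsupport, away from the zero section, is the cone over a smooth Legendrian projecting properly to $\BR^n$. By Sard's theorem there is a regular value $y$ of both projections with $f(y)>a$. The restrictions of the two sheaves to $\{y\}\times\BR$ then have finitely many singular points and finite dimensional stalks. The same follows for $(K'F)_y$, which is therefore a finite sum of bars.

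Restricting the interleaving of Step 1 to $y$, we find that $KP\otimes k_{[0,f(y))}$ and $P\otimes(K'F)_y$ are $\epsilon$-interleaved. The first object is the fibre of $\eta_{f(y)}$ on $KP$. This map vanishes because $f(y)>a$. Hence $KP$ is a direct summand of that object, and the claim follows.

{\bf Step 3:} {\it Conclusion.}

By Step 2, the map $\eta_{2\epsilon}$ of $KP$ is a finite sum of maps, each factoring through a single $P\otimes I$. Since $KP$ is $a$-rigid, all of them are multiples of $\eta_{2\epsilon}$ and one of them is non-zero. So $\eta_{2\epsilon}$ itself factors through a single $P\otimes I$. If $I$ has finite length $b$, then $\eta_b$ vanishes on $P\otimes I$. Thus $\eta_{b+2\epsilon}$ vanishes on $KP$, which forces $b\geq a-2\epsilon$. In any case $I$ is $3\epsilon$-interleaved with a bar $I'$ of length greater than $a$, and $P\otimes I'$ is a sum of at most two shifts of $P$. Selecting a summand once more, we obtain a shift $P'$ of $P$ and maps
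\begin{equation*}
KP\xrightarrow{\ \alpha\ }P'\xrightarrow{\ \beta\ }T_{8\epsilon}KP\qquad\text{with}\quad\beta\alpha=\eta_{8\epsilon}.
\end{equation*}
Rigidity of $P'$ gives $\alpha\beta=\lambda\eta_{8\epsilon}$ for some $\lambda\in k$. Computing $\beta\alpha\beta\alpha$ in two ways yields $\eta_{16\epsilon}=\lambda\eta_{16\epsilon}$, so $\lambda=1$. Hence $(\eta_{8\epsilon}\alpha,\beta)$ is an $8\epsilon$-interleaving.
\end{proof}

\subsection{Quantization of transition maps}
\label{subsec:transition}

For a ball $B$, let $\widehat B$ denote the closure of $2\Lambda B$.

\begin{definition}
A map $\phi:\widehat B\to X$ is {\it approximable} if it is injective and is the uniform limit on $\widehat B$ of compactly supported Hamiltonian diffeomorphisms $\phi_{H_j}$. A {\it quantization} of $\phi$ is a limit of shifts of the kernels $K_{H_j}P_B$, for some such sequence.
\end{definition}

A symplectic embedding of a neighbourhood of a closed round ball agrees on that ball with a compactly supported Hamiltonian diffeomorphism. So a symplectic homeomorphism defined near the origin is approximable on $\widehat B$ for all small $B$.

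\begin{prop}
\label{prop:quantization}
Let $\phi:\widehat B\to X$ be approximable and let $a$ be the capacity of $B$.
\begin{enumerate}
\item A quantization $A$ of $\phi$ exists and is $a$-rigid. Every other quantization is isomorphic to $T_cA[d]$ for a unique $(c,d)\in\BR\times\BZ$.
\item We have $A=P_UAP_B$ for every open set $U\supset\phi(\ol B)$.
\item The functor $A$ is fully faithful on $\MT(B)$. More generally, an external product of quantizations is fully faithful on the category of the corresponding product of balls.
\item Suppose that $\phi(\widehat B)\subset B'$ and that $\phi':\widehat{B'}\to X$ is approximable, with quantization $A'$. Then $\phi'\circ\phi$ is approximable and $A'A$ is a quantization of it.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $\phi_H$ and $\phi_{H'}$ are both $\delta$-close to $\phi$ on $\widehat B$. For small $\delta$, invariance of domain and a degree argument give $\phi_{H'}(\Lambda B)\subset\phi_H(\widehat B)$. Thus for $z\in\Lambda B$ the point $z'=\phi_H^{-1}\phi_{H'}(z)$ lies in $\widehat B$, and $|\phi(z')-\phi(z)|\leq2\delta$. Since $\phi^{-1}$ is uniformly continuous, $\phi_H^{-1}\phi_{H'}$ tends to the identity uniformly on $\Lambda B$ as $\delta\to0$. By Proposition \ref{prop:local}, the distance from $K_{H'}P_B$ to a suitable shift of $K_HP_B$ tends to zero with $\delta$.

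It follows that suitable shifts of a subsequence of $K_{H_j}P_B$ form a Cauchy sequence. So a quantization $A$ exists. It also follows that any other quantization is a limit of shifts of $A$. The remaining assertions are Lemma \ref{lem:rigid_limits}.

(2) For large $j$ we have $\phi_{H_j}(B)\subset U$, hence $Q_UK_{H_j}P_B=0$. So $Q_UA$ has distance zero from $0$ and vanishes (see appendix \ref{sec:limits}). In the same way $AQ_B=0$.

(3) The functor in question is a limit of fully faithful functors, so Lemma \ref{lem:faithful_limits} applies.

(4) The maps $\phi_{H_j'}\circ\phi_{H_j}$ converge uniformly to $\phi'\circ\phi$ on $\widehat B$. The kernel $A'A$ is a limit of shifts of $K_{H_j'}P_{B'}K_{H_j}P_B$, and for large $j$ this equals $K_{H_j'}K_{H_j}P_B$.
\end{proof}

\subsection{Gluing}
\label{subsec:gluing}

A {\it ball in $M$} is a pair $(B,\iota)$, where $B\subset X$ is a ball and $\iota$ is the inverse of a chart of $M$, defined on a neighbourhood of $\widehat B$. We declare that $(B,\iota)<(B',\iota')$ if $\iota(\widehat B)\subset\iota'(B')$ and the transition map $\iota'^{-1}\circ\iota$ is approximable on $\widehat B$. This relation is irreflexive, and it is transitive by Proposition \ref{prop:quantization}(4). Let $\MB$ be the resulting poset. We usually suppress $\iota$ and also regard $B$ as a subset of $M$.

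We will use the following form of the nerve theorem \cite[Theorem A.3.1]{Lur}.

\begin{lem}
\label{lem:nerve}
Let $p\mapsto O_p$ be an order preserving map from a poset $\MP$ to the contractible open subsets of a space $Y$. Suppose that for every $y\in Y$ the set $\{p\mid y\in O_p\}$ is non-empty and directed downwards. Then the natural maps $|\MP|\leftarrow\operatorname{hocolim}_pO_p\rightarrow Y$ are weak equivalences.
\end{lem}

Given finitely many balls containing a point of $M$, a sufficiently small ball centred at this point is less than all of them. Hence $|\MB|$ is weakly equivalent to $M$.

\begin{proof}[Proof of Theorem \ref{thm:quantization}]
We construct a functor $\MB\to\Cat$. Let $\widetilde\MB\subset\MB\times\Cat$ be the subcategory whose objects are the pairs $(B,\MT(B))$. Its morphisms over $B<B'$ are the quantizations of the transition map, and its morphisms over $B=B$ are the shifts of the identity. By Proposition \ref{prop:quantization}, these morphisms are closed under composition. They are rigid, so they have automorphism group $k^\times$ and no negative self-extensions. Thus the mapping spaces of $\widetilde\MB$ are $1$-truncated, and a section of $\widetilde\MB\to\MB$ is given by a pseudofunctor.

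Choose a quantization $A_{B'B}$ for every relation $B<B'$. For $B<B'<B''$ we have
\begin{equation}
\label{eq:composition}
A_{B''B'}A_{B'B}\cong T_cA_{B''B}[d]
\end{equation}
for a unique $(c,d)$. These pairs form a $2$-cocycle on $|\MB|$. Since $H^2(M;\BR\times\BZ)=0$, we can shift the kernels $A_{B'B}$ so that the cocycle vanishes. Now choose isomorphisms \eqref{eq:composition}. Their failure to be associative is a $3$-cocycle with values in $k^\times$. Since $H^3(M;k^\times)=0$, we can rescale them so that they are associative. This is the required pseudofunctor.
\end{proof}

\subsection{Definition of the ring}
\label{subsec:ring}

Fix a diagram as in Theorem \ref{thm:quantization} and an integer $m\geq1$. Let $\MW$ be the poset of tuples $W=(B_1,\dots,B_m)\in\MB^m$ in which any two entries are either equal or have disjoint closures in $M$. The group $S_m$ acts on $\MW$. The fixed subposet $\MW^g$ is closed upwards, because $B_i=B_j$ and $W\leq W'$ force $B_i'$ and $B_j'$ to intersect, hence to be equal. We identify $\MB$ with the subposet of constant tuples.

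The set $B_1\times\dots\times B_m$ meets $\Fix(g)$ if and only if $W\in\MW^g$, and in this case the intersection is a product of balls. Lemma \ref{lem:nerve} therefore gives weak equivalences
\begin{equation}
\label{eq:nerves}
|\MW|\simeq M^m,\qquad|\MW^g|\simeq\Fix(g),\qquad|\MW\setminus\MW^g|\simeq M^m\setminus\Fix(g),\qquad|\MB|\simeq M.
\end{equation}
They are compatible with inclusions and with the action of $S_m$.

For $W\in\MW$ we set
\begin{equation*}
\MT(W)\coloneqq\MT(B_1)\otimes\dots\otimes\MT(B_m)\qquad\text{and}\qquad\MC(W)\coloneqq\Big(\bigoplus_{B\in\{B_1,\dots,B_m\}}\MT(B)\Big)^{\otimes m},
\end{equation*}
where each distinct ball occurs once in the sum. The group $S_m$ acts on $\MC(W)$ by permuting tensor factors, and $\MT(W)$ is a direct summand of $\MC(W)$. Both categories depend functorially on $W$.

\begin{lem}
\label{lem:faithful}
For $W\leq W'$, the $S_m$-equivariant functor $\MC(W)\to\MC(W')$ is fully faithful.
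\end{lem}

\begin{proof}
Expand the tensor power as a direct sum over $m$-tuples of balls. On each summand the functor is fully faithful by Proposition \ref{prop:quantization}(3). Suppose that two distinct summands are mapped to the same summand of $\MC(W')$. In some position their balls differ, and hence have disjoint closures. By Proposition \ref{prop:quantization}(2), the two images lie in the categories of two open sets with disjoint closures. So they are orthogonal.
\end{proof}

For $W\leq W'$, let $j:\MT(W)\to\MC(W')$ be the natural functor. The complex of natural transformations
\begin{equation}
\label{eq:algebra}
\bigoplus_{g\in S_m}\Hom(j,g\circ j)
\end{equation}
is an $S_m$-graded associative algebra. The product of $\alpha:j\to gj$ and $\beta:j\to hj$ is the composite of $\alpha$ with $g(\beta):gj\to ghj$. Formally, \eqref{eq:algebra} is the opposite of the endomorphism algebra of $j$ in the homotopy orbit category of $\operatorname{Fun}(\MT(W),\MC(W'))$, on which $S_m$ acts by postcomposition.

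Precomposition and postcomposition make \eqref{eq:algebra} contravariant in $W$ and covariant in $W'$. In other words, it is a functor on the twisted arrow category of $\MW$. By Lemma \ref{lem:faithful}, it inverts the arrows which change only $W'$. The projection to $W$ is a localization at these arrows, being a cocartesian fibration with contractible fibres. Hence \eqref{eq:algebra} descends to a presheaf of algebras
\begin{equation*}
\MA=\bigoplus_{g\in S_m}\MA_g
\end{equation*}
on $\MW$. The construction is natural under reordering of the index set $\{1,\dots,m\}$. So $\MA$ is $S_m$-equivariant, with $\gamma$ carrying $\MA_g(W)$ to $\MA_{\gamma g\gamma^{-1}}(\gamma W)$.

\begin{lem}
\label{lem:local_system}
The presheaf $\MA_g$ vanishes outside $\MW^g$. On $\MW^g$ it is a local system of rank one, placed in degree $n|g|$.
\end{lem}

\begin{proof}
We compute $\MA_g(W)$ with $W'=W$. If $gW\neq W$, then $j$ and $gj$ take values in different summands of $\MC(W)$, so $\MA_g(W)=0$. If $gW=W$, then $\MA_g(W)$ is the complex of natural transformations $\id\to g$ on $\MT(B_1\times\dots\times B_m)$. By Lemmas \ref{lem:restriction} and \ref{lem:linear}, it is $k[-n|g|]$.

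Let $W\leq W'$ in $\MW^g$. Replace each distinct entry of $W$ by a very small ball inside it, whose chart is a translate of the chart of the corresponding entry of $W'$. This gives $W''\leq W$ in $\MW^g$. The transition maps from $W''$ to $W'$ are translations, hence restrictions of compactly supported Hamiltonian diffeomorphisms. By Proposition \ref{prop:quantization}(1), their quantizations extend to equivalences of $\MT(X)$. The external product of these equivalences commutes with $g$. Lemma \ref{lem:restriction} now shows that $\MA_g(W')\to\MA_g(W'')$ is an isomorphism. This map factors through $\MA_g(W)$, and all three spaces are one-dimensional. So $\MA_g(W')\to\MA_g(W)$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Define $R_G$ to be the cohomology of the homotopy fixed points
\begin{equation*}
\Big(\lim_{W\in\MW}\ \bigoplus_{g\in Z(G)}\MA_g(W)\Big)^{hG}.
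\end{equation*}
Since $\MA$ is a presheaf of $k$-algebras, $R_G$ is an algebra over $H_G^*(|\MW|)=H_G^*(M^m)$.

The presheaf $\MA_g$ vanishes outside the upward closed set $\MW^g$, so its limit can be computed over $\MW^g$. By \eqref{eq:nerves} and Lemma \ref{lem:local_system}, the summand of $R_G$ indexed by $g$ is the cohomology of the Borel construction of $\Fix(g)$ with coefficients in a rank one local system, shifted by $n|g|$. This local system is trivial. Indeed, $k^\times=\{\pm1\}$, the order of $G$ is odd, and $\Fix(g)$ is a power of $M$, so that $H^1(\Fix(g);k^\times)=0$. Let $\theta_g$ be a generator, with $\theta_1$ the unit. It is unique up to sign.

The forgetting and symmetry properties follow from the equivariance of $\MA$ and this uniqueness. For the other three, we use that restriction to a $G$-invariant subposet is a ring homomorphism. Restriction to $\MW\setminus\MW^g$ kills $\theta_g$, and hence $\theta_g\theta_{g^{-1}}$. This is the support property. Restriction to $\MB$ yields an associative $H_G^*(M)$-algebra which is free on the $\theta_g$. The classes $\mu_{g,h}$ have even degree, so associativity is the cocycle property.

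Finally, restrict to a single constant tuple $W=(B,\dots,B)$. Precomposition and postcomposition with the inclusion $\MT(B)^{\otimes m}\to\MT(X)^{\otimes m}$ give an equivariant map of algebras from $\bigoplus_g\Hom(\id,g)$, formed on $\MT(X)^{\otimes m}=\MT(T^*E)$, to $\MA(W)$. It is an equivalence by Lemma \ref{lem:restriction}. The normalization property therefore follows from Lemma \ref{lem:linear}.
\end{proof}

\section{Application to spheres}
\label{sec:application}

Suppose that $M=S^{2n}$ carries a $C^0$ symplectic structure and that $n\geq2$. Then $M$ is admissible. We use the standard smooth structure of the sphere to compute in cohomology. It need not be related to the given atlas. Let $x\in H^{2n}(M)$ be the orientation class and let $x_i\in H^{2n}(M^m)$ be its pullback from the $i$-th factor. From now on $m\in\{3,9\}$.

\subsection{The non-equivariant ring}

\begin{lem}
\label{lem:transpositions}
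Let $g\in S_m$ and let $t=(i\,j)$ be a transposition. In the ring associated with the trivial group we have
\begin{equation*}
\theta_g\theta_t=
\begin{cases}
\pm\theta_{gt}&\text{if $i$ and $j$ lie in different cycles of $g$,}\\
\pm(x_i+x_j)\,\theta_{gt}&\text{otherwise.}
\end{cases}
\end{equation*}
\end{lem}

\begin{proof}
In the first case $|gt|=|g|+1$, so $\mu_{g,t}$ has degree zero. Moreover $E^g+E^t=E$ and $E^{gt}=E^g\cap E^t$. The normalization property gives $\mu_{g,t}=\pm1$.

For any $h$, the degree $2n|h|$ of $\mu_{h,h^{-1}}$ is the codimension of $\Fix(h)$. By the support property and the Thom isomorphism, $\mu_{h,h^{-1}}$ is a scalar multiple of the class dual to $\Fix(h)$. The same holds equivariantly. In particular $\theta_t^2=\lambda(x_i+x_j)$ for some $\lambda\in k$.

To see that $\lambda\neq0$, choose a transposition $s$ such that $h=st$ is a $3$-cycle. Let $u$ generate $H^2(B\langle h\rangle)$. The $\langle h\rangle$-equivariant class $\mu_{h,h^{-1}}$ restricts to $\pm u^{2n}\neq0$ at a point of $M$. So it is a non-zero multiple of the class dual to $\Fix(h)$. By the forgetting property, the same is true non-equivariantly, and $\Fix(h)$ is not null-homologous. Hence $0\neq\theta_h\theta_{h^{-1}}=\pm\theta_s\theta_t\theta_t\theta_s$, and so $\lambda=\pm1$.

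In the second case, $i$ and $j$ lie in different cycles of $gt$. Therefore $\theta_g\theta_t=\pm\theta_{gt}\theta_t^2$.
\end{proof}

Let $G$ be the elementary abelian group of order $m$, embedded in $S_m$ through its action on itself. Every element $g\neq1$ consists of $m/3$ cycles of length $3$. The next lemma is a case of the computation in \cite{LS03}.

\begin{lem}
\label{lem:integral}
Let $g,h\in G$. If $g$, $h$ and $gh$ are all different from $1$, then the equivariant integral $\int_{\Fix(gh)}\mu_{g,h}\in H^*(BG)$ equals $\pm1$. Otherwise it vanishes.
\end{lem}

\begin{proof}
The degree of $\mu_{g,h}$ is $n(|g|+|h|-|gh|)$. If one of the three elements is trivial, this is less than the dimension of $\Fix(gh)$, and the integral vanishes. Otherwise both numbers equal $2nm/3$. The integral then lies in $H^0(BG)=k$, and we may compute it non-equivariantly.

Write $h=t_1\cdots t_{2m/3}$, using two transpositions for each cycle. By Lemma \ref{lem:transpositions} we have $\theta_h=\pm\theta_{t_1}\cdots\theta_{t_{2m/3}}$. The cohomology of the fixed set of a permutation is a tensor product of copies of $H^*(M)$, one for each cycle. By the same lemma, right multiplication by $\theta_{t_i}$ acts, up to sign, in one of two ways. If it joins two cycles, it is the product of the Frobenius algebra $H^*(M)$. If it splits a cycle, it is the coproduct
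\begin{equation*}
1\mapsto x\otimes1+1\otimes x,\qquad x\mapsto x\otimes x.
\end{equation*}
Consequently $\pm\mu_{g,h}$ is the image of $1$ under the operator which the two-dimensional topological field theory of $H^*(M)$ assigns to a cobordism made of $2m/3$ pairs of pants.

The components of this cobordism correspond to the orbits of $\langle g,h\rangle$. The component of an orbit of size $3b$ has $b$ incoming circles, $b$ outgoing circles and $2b$ pairs of pants. So it has genus one. The handle operator is multiplication by $2x$, and thus this component sends $1$ to $2x^{\otimes b}$. The integral is therefore a power of $2$, up to sign. This is $\pm1$ in $\BF_3$.
\end{proof}

\subsection{Localization}

We identify a character $\chi:G\to\BF_3$ with the Euler class of the complex line on which $G$ acts by $\exp(2\pi i\chi/3)$. These classes generate a polynomial ring $S\subset H^*(BG)$, over which $H^*(BG)$ is free. The real regular representation $\BR[G]$ is the sum of $\BR$ and one such line for each pair $\pm\chi$ of non-zero characters. We have $E=\BR^n\otimes\BR[G]$.

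The fixed set of $G$ in $\Fix(g)$ is $M$. Its normal bundle is $TM\otimes V_g$, where $V_g\coloneqq\BR[G]^g/\BR$. Since $TM\oplus\BR$ is trivial and $e(V_g)$ is a non-zero element of $S$, the equivariant Euler class of this bundle is $e(V_g)^{2n}$, up to sign. Write
\begin{equation*}
\mu_{g,h}|_M=\mu^0_{g,h}+\mu^1_{g,h}\,x\in H^*(BG)[x]/(x^2).
\end{equation*}
The normalization property computes $\mu^0_{g,h}$ and shows that it is a non-zero element of $S$. The localization formula for elementary abelian groups (see \cite{AP93}) says that the integral of an equivariant class equals the integral over the fixed set of its restriction, divided by the Euler class of the normal bundle. Hence
\begin{equation}
\label{eq:ell}
\ell_{g,h}\coloneqq\frac{\mu^1_{g,h}}{\mu^0_{g,h}}=\pm\frac{e(V_{gh})^{2n}}{\mu^0_{g,h}}\int_{\Fix(gh)}\mu_{g,h}
\end{equation}
lies in the field of fractions of $S$. Comparing coefficients of $1$ and $x$ in the cocycle property, we obtain
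\begin{equation}
\label{eq:cocycle}
\ell_{g,h}+\ell_{gh,l}=\ell_{h,l}+\ell_{g,hl}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
There is nothing to prove for $n=1$, so let $n\geq2$.

{\bf Step 1:} {\it The number $n$ is odd.}

Take $m=3$. Let $g$ generate $G$ and let $u$ be a non-zero character. We have $V_{g^2}=0$ and $\mu^0_{g,g}=\pm u^n$. By \eqref{eq:ell} and Lemma \ref{lem:integral},
\begin{equation*}
\ell_{g,g}=\pm u^{-n}\qquad\text{and}\qquad\ell_{g,g^2}=\ell_{g,1}=0.
\end{equation*}
Equation \eqref{eq:cocycle} for the triple $(g,g,g^2)$ thus gives $\ell_{g^2,g^2}=-\ell_{g,g}$. On the other hand, a transposition conjugates $g$ to $g^2$, sends $u$ to $-u$ and fixes $M$ pointwise. The symmetry property therefore gives $\ell_{g^2,g^2}=(-1)^n\ell_{g,g}$. Here the undetermined sign in that property cancels in the quotient \eqref{eq:ell}. As $\ell_{g,g}\neq0$, it follows that $n$ is odd. This already excludes $S^4$.

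{\bf Step 2:} {\it The number $n$ is a power of $3$.}

Take $m=9$. Let $(g',h')$ be any basis of $G$. Let $\chi$ be the character with $\chi(g')=\chi(h')=1$ and let $\chi'$ be a non-zero character vanishing on $g'h'$. Up to sign, these are the only characters which vanish on neither $g'$ nor $h'$. The two factors in the normalization property are therefore $\pm\chi^n\chi'^n$ and $\pm\chi'^n$. Moreover $e(V_{g'h'})=\pm\chi'$. We conclude that
\begin{equation*}
\ell_{g',h'}=\pm\chi^{-n}.
\end{equation*}
Now fix a basis $(g,h)$ with dual basis $(u,v)$. For the bases $(g,gh)$, $(g,h)$ and $(g^2,h)$, the character $\chi$ is $u$, $u+v$ and $v-u$, respectively. For the pair $(g,g)$ we have $\mu^0_{g,g}=\pm\big(u(u+v)(u-v)\big)^n$ and $e(V_{g^2})=\pm v$. So \eqref{eq:cocycle} for the triple $(g,g,h)$ reads
\begin{equation}
\label{eq:final}
\frac{v^{2n}}{(u^3-uv^2)^n}=\pm\frac1{u^n}\pm\frac1{(u+v)^n}\pm\frac1{(u-v)^n}
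\end{equation}
for some choice of signs.

Write $n=3^jn'$ with $n'$ prime to $3$. Cubing is an injective endomorphism of the field $\BF_3(u,v)$, so \eqref{eq:final} also holds with $n'$ in place of $n$. Set $v=1$, multiply by $u^{n'}$ and expand at $u=0$. This gives
\begin{equation*}
(1-u^2)^{-n'}\equiv\pm1\pmod{u^{n'}}.
\end{equation*}
The coefficient of $u^2$ on the left is $n'$, which is non-zero in $\BF_3$. Hence $n'\leq2$. By Step 1 we have $n'=1$.
\end{proof}

\appendix

\section{Limits in the interleaving distance}
\label{sec:limits}

Since $k_{[0,\infty)}$ is the colimit of the sheaves $k_{[-\epsilon,\infty)}$ as $\epsilon\downarrow0$, every object satisfies $F=\colim_{\epsilon\downarrow0}T_{-\epsilon}F$. This has two consequences. First,
\begin{equation}
\label{eq:right_continuity}
\Hom(F,T_cF')=\lim_{c'\downarrow c}\Hom(F,T_{c'}F'),
\end{equation}
where the right hand side is a homotopy limit. Second, if $\eta_\epsilon$ vanishes on $F$ for all $\epsilon>0$, then $F=0$.

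\begin{lem}
\label{lem:rigid_limits}
\begin{enumerate}
\item If $A$ and $A'$ are limits of the same sequence of $a$-rigid objects, then they are $a$-rigid and isomorphic.
\item If $A$ is $a$-rigid and $A'$ is a limit of shifts of $A$, then $A'\cong T_cA[d]$ for a unique $(c,d)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $N_c$ be the total cohomology of $\Hom(A,T_cA')$. For every $\epsilon>0$, this persistence module is $\epsilon$-interleaved with one which vanishes for $c<0$ and is constant, equal to $k$ in degree zero, for $0\leq c<a$. So for $c<c'<a$, the map $N_c\to N_{c'}$ vanishes if $c<0$, and has one-dimensional image in degree zero if $c>0$. In particular the towers in \eqref{eq:right_continuity} are Mittag-Leffler. It follows that $N_c=0$ for $c<0$ and that $N_c=k$ for $0\leq c<a$, with bijective structure maps. Taking $A'=A$ shows that $A$ is $a$-rigid, and likewise $A'$ is.

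Let $w:A\to A'$ generate $N_0$. Let $\alpha:A\to T_\epsilon A'$ and $\beta:A'\to T_\epsilon A$ be an interleaving with $2\epsilon<a$. By rigidity, $\beta w=\lambda\eta_\epsilon$ and $w\beta=\lambda'\eta_\epsilon$ for scalars $\lambda,\lambda'$. We have $\lambda\neq0$ because $\alpha\beta w=\eta_{2\epsilon}w\neq0$, and computing $w\beta w$ in two ways gives $\lambda'=\lambda$. Let $C$ be the cone of $w$. The first identity shows that $\eta_\epsilon:C\to T_\epsilon C$ lifts to $T_\epsilon A'$. The second shows that $A'\to C\to T_\epsilon C$ vanishes. So $\eta_{2\epsilon}$ vanishes on $C$. Since $\epsilon$ is arbitrarily small, $C=0$.

(2) Suppose that $A$ and $T_cA[d]$ are $\epsilon$-interleaved with $2\epsilon<a$. Then there are non-zero maps $A\to T_{\epsilon+c}A[d]$ and $A\to T_{\epsilon-c}A[-d]$. Rigidity first gives $|c|\leq\epsilon$ and then $d=0$. This proves uniqueness. It also shows that if $T_{c_j}A[d_j]$ converges, then $(c_j,d_j)$ converges to some $(c,d)$. Now apply (1) to the two limits $T_cA[d]$ and $A'$.
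\end{proof}

\begin{lem}
\label{lem:faithful_limits}
If the kernels $A_j$ are fully faithful on $\MT(U)$ and converge to $A$, then $A$ is fully faithful on $\MT(U)$.
\end{lem}

\begin{proof}
Let $F,F'\in\MT(U)$, and let $\alpha:A\to T_\epsilon A_j$ and $\beta:A_j\to T_\epsilon A$ be an interleaving. On cohomology, $w\mapsto\alpha w\beta$ defines a map
\begin{equation*}
H^*\Hom(AF,T_cAF')\longrightarrow H^*\Hom(A_jF,T_{c+2\epsilon}A_jF')=H^*\Hom(F,T_{c+2\epsilon}F').
\end{equation*}
By naturality of $\alpha$ and $\beta$, its composite in either order with the map induced by $A$ is composition with $\eta_{2\epsilon}$. Since $\epsilon$ is arbitrarily small, $A$ induces a pro-isomorphism of the cohomology towers as $c\downarrow0$. The lemma follows from \eqref{eq:right_continuity}.
\end{proof}

\section{Computation of the linear model}
\label{sec:linear}

The functor by which $g\in S_m$ acts on $\MT(T^*E)$ has kernel $k_{\Delta_g\times[0,\infty)}$, where $\Delta_g\coloneqq\{(gy,y)\mid y\in E\}$.

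\begin{lem}
\label{lem:restriction}
Let $U\subset T^*E$ be a product of balls which is invariant under $g$. Restriction of natural transformations $\id\to g$ from $\MT(T^*E)$ to $\MT(U)$ is an isomorphism of complexes.
\end{lem}

\begin{proof}
The functor $g$ commutes with $P_U$ and $Q_U$. So the target of the restriction map is $\Hom(P_U,gP_U)=\Hom(P_U,g)$, and its fibre is $\Hom(Q_U,g)$. We show that this vanishes.

For a kernel $A$, set $L(A)\coloneqq R\Gamma_c(\Delta_g\times\{0\};A)$. The sheaf $k_{\Delta_g\times(0,\infty)}$ has microsupport in $\{\tau\leq0\}$. Hence $\Hom(A,g)=\Hom(A,k_{\Delta_g\times\{0\}})$, and by Verdier duality this is dual to $L(A)$ up to a change of degree. It remains to prove that $L(Q_U)=0$. Since $L$ commutes with colimits, the wrapping formula reduces this to the claim that $L(K_H)=0$ for every $H\in C_c^\infty(T^*E)$ which is nonincreasing along rays from the origin and satisfies $H(0)>0$.

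The family $H_r(z)\coloneqq r^2H(z/r)$ is nondecreasing in $r$ and tends to $+\infty$ everywhere. By naturality of the construction in \cite{GKS12}, its sheaf $\MK$ is the pullback of $K_H$ under
\begin{equation*}
(y,y',t,r)\longmapsto(y/r,\ y'/r,\ t/r^2).
\end{equation*}
These dilations preserve $\Delta_g\times\{0\}$. Applying $L$ to the family $\MK$ therefore gives a constant sheaf in the variable $r$. By proper base change, $L$ takes both arrows in \eqref{eq:continuation} to isomorphisms. Using the wrapping formula for the open set $T^*E$, we obtain
\begin{equation*}
L(K_H)=\colim_{r\to\infty}L(K_{H_r})=L(Q_{T^*E})=0.\qedhere
\end{equation*}
\end{proof}

\begin{lem}
\label{lem:linear}
On $\MT(T^*E)$ we have $\Hom(\id,g)=k[-n|g|]$. If a $3$-group $G\subset S_m$ centralizes $g$ and $h$, then the $G$-equivariant generators satisfy
\begin{equation*}
\theta_g\theta_h=\pm\,e\big(E/(E^g+E^h)\big)\;e\big(E^{gh}/(E^g\cap E^h)\big)\;\theta_{gh}.
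\end{equation*}
\end{lem}

\begin{proof}
The external product with $k_{[0,\infty)}$ is fully faithful, so we can work with sheaves on $E\times E$. Put $D_0=\Delta_1$, $D_1=\Delta_g$ and $D_2=\Delta_{gh}$, and denote intersections by multiple indices. Projection to the second factor identifies each $D_i$ with $E$. It identifies $D_{01}$, $D_{12}$, $D_{02}$ and $D_{012}$ with $E^g$, $E^h$, $E^{gh}$ and $E^g\cap E^h$, respectively.

The complex $\Hom(k_{D_i},k_{D_j})$ computes the cohomology of $D_j$ with support in $D_{ij}$. It is freely generated, also equivariantly, by the Thom class of $D_{ij}\subset D_j$. As a morphism, this generator is the restriction $k_{D_i}\to k_{D_{ij}}$ followed by the Gysin map to $k_{D_j}$. The codimension of $E^g$ is $n|g|$, which proves the first assertion.

Up to sign, $\theta_g\theta_h$ is the composite
\begin{equation*}
k_{D_0}\to k_{D_{01}}\to k_{D_1}\to k_{D_{12}}\to k_{D_2},
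\end{equation*}
where we omit degrees. The two middle arrows give the restriction to $D_{12}$ of the Thom class of $D_{01}\subset D_1$. This is $e(D_1/(D_{01}+D_{12}))$ times the Thom class of $D_{012}\subset D_{12}$. The whole composite is therefore this Euler class times the Thom class of $D_{012}\subset D_2$, regarded as a class with support in $D_{02}$. The latter is $e(D_{02}/D_{012})$ times the Thom class of $D_{02}\subset D_2$.
\end{proof}

\end{document}
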